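# Uniqueness of affine interval exchanges with typical rotation number and arbitrary slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every interval exchange transformation $T=(\pi,\lambda)$ and every vector $\omega\perp\lambda$, there is exactly one affine interval exchange of $[0,1)$ with log-slope vector $\omega$ that is semi-conjugate to $T$. This answers a question of Marmi, Moussa and Yoccoz. The exceptional set of $\lambda$ has positive Hausdorff codimension. The proof also gives uniqueness of conformal measures for all potentials of bounded variation, and a higher-genus version of the Katok–Herman ergodicity theorem.

## 1. Introduction

Let $T=(\pi,\lambda)$ be an irreducible interval exchange transformation (IET) of $[0,1)$, on $d\ge2$ intervals, without connections. Let $\mathrm{Aff}(T,\omega)$ be the set of affine interval exchanges of $[0,1)$ with log-slope vector $\omega$ and the same Rauzy path as $T$. As in [MMY, T], these are the affine exchanges *semi-conjugate* to $T$.

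**Known results.** Marmi, Moussa and Yoccoz [MMY, §2.1] proved that $\mathrm{Aff}(T,\omega)$ is compact and convex. For uniquely ergodic $T$, they proved that it is nonempty exactly when $\langle\omega,\lambda\rangle=0$. They suggested that it is typically a single point.

Trujillo [T] proved this for almost every $T$ when $\omega$ lies in the central-stable space of the Kontsevich–Zorich cocycle. Cunha and Smania [CS] had obtained a similar result for bounded combinatorics. In genus $g$ the central-stable space has codimension $g-1$ in $\lambda^\perp$, so for $g\geq2$ it is a null set of admissible slopes. Berk, Frączek, Kotlewski and Trujillo [BFKT] proved uniqueness of the associated conformal measure for self-similar IETs of hyperbolic type, again for central-stable $\omega$, and left the unstable case open.

**New results.** In each Rauzy diagram we construct one finite path $\gamma_*$. Call an infinite path *good* if it contains $\gamma_*$ infinitely often.

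**Theorem A.** *If $T=(\pi,\lambda)$ has a good path, then $\mathrm{Aff}(T,\omega)$ has exactly one element for every $\omega$ with $\langle\omega,\lambda\rangle=0$. For each irreducible $\pi$, the normalized vectors $\lambda$ without a good path form a meagre set of Hausdorff dimension less than $d-1$. In particular, this set is Lebesgue-null.*

A Borel probability measure $\nu$ is *$\varphi$-conformal* for a bijection $f$ if $\nu(fX)=\int_Xe^\varphi\,d\nu$ for all Borel sets $X$.

**Theorem B.** *If an IET has a good path, then every function $\varphi$ of bounded variation admits at most one $\varphi$-conformal measure.*

**Theorem C.** *Let $f$ be a generalized interval exchange with a good path. Assume that its branches are absolutely continuous, with $Df=e^\varphi$ a.e. for some $\varphi$ of bounded variation. Then one of the following holds.*

1. *$f$ is topologically conjugate to an IET and is ergodic for Lebesgue measure.*
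2. *There is an interval whose iterates are pairwise disjoint intervals, with union of full Lebesgue measure.*

For circle maps, results of this kind are due to Conze–Guivarc'h [CG] and Douady–Yoccoz [DY] (uniqueness), and to Katok and Herman (ergodicity, see [H]).

**Method.** The proof in [T] uses times at which the renormalized slopes are bounded. For unstable $\omega$ they tend to infinity. We show instead that, infinitely often, one Rokhlin tower carries a definite mass for all conformal measures at once.

Near a periodic IET with a single cycle, this holds unless the Birkhoff sums along the cycle have two nearly tied maxima. A tie confines the slopes to a neighbourhood of a finite union of subspaces. By concatenating finitely many periodic approximations, we lower the dimensions of these subspaces until none is left.

Approximation by a single cycle goes back to Veech [V]. Extrema of Birkhoff sums were used to construct wandering intervals in [BHM, MMY].

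## 2. Preliminaries and the key proposition

### Rauzy induction

The facts in this subsection are standard; see [Y] and [MMY, §1].

Let $\mathcal A$ be an alphabet of $d$ letters, and let $\pi=(\pi_t,\pi_b)$ be irreducible. A generalized interval exchange (GIET) $f$ maps half-open intervals $I_\alpha$, ordered by $\pi_t$, by increasing homeomorphisms onto intervals ordered by $\pi_b$. A *connection of length $l\geq 0$* is a relation $f^l(x)=x'$, where $x$ is an interior endpoint of the partition $\{fI_\alpha\}$ and $x'$ is an interior endpoint of $\{I_\alpha\}$.

Rauzy induction produces first return maps $f_n$ on intervals $I^n=\bigsqcup_\alpha I^n_\alpha$, with return times $h^n_\alpha$. The *floors* $f^kI^n_\alpha$, $0\le k<h_\alpha^n$, form the *tower* $\alpha$ of level $n$. The floors of level $n$ partition the domain. Their left-to-right order, and the inclusions between floors of different levels, depend only on the Rauzy path. Every interior endpoint of $\{I^n_\alpha\}$ hits an interior endpoint of $\{I_\alpha\}$ before returning to $I^n$.

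Let $\alpha_t,\alpha_b$ be the last letters of the two rows. In a top arrow $\alpha_t$ wins and $\alpha_b$ loses; in a bottom arrow the roles are reversed. In both cases the loser has return word $\alpha_b\alpha_t$, and each other letter is its own return word. Composing these rules along a finite path $\gamma$ gives return words $\sigma_\gamma(\alpha)$.

Write $[U]\in\mathbb Z^{\mathcal A}$ for the vector counting the letters of a word $U$. Let $B_\gamma$ be the invertible matrix with rows $[\sigma_\gamma(\alpha)]$. For every positive $\lambda'$, the IET with lengths $B_\gamma^T\lambda'$ follows $\gamma$ and arrives at lengths $\lambda'$.

An IET without connections has an *$\infty$-complete* path (every letter wins infinitely often), and $|I^n|\to0$. Every $\infty$-complete path comes from such an IET, and every GIET with this path is semi-conjugate to it. Along such a path, the matrix from any level to any sufficiently later level is positive. The IET is uniquely ergodic if and only if the cones $B_\gamma^T\mathbb R_{\geq 0}^{\mathcal A}$, over initial segments $\gamma$, shrink to a ray.

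For $v\in\mathbb R^{\mathcal A}$ put
$$y^t_k(v)=\sum_{\pi_t(\alpha)\le k}v_\alpha,\qquad y^b_k(v)=\sum_{\pi_b(\alpha)\le k}v_\alpha,\qquad \delta_\alpha(v)=y^b_{\pi_b(\alpha)-1}(v)-y^t_{\pi_t(\alpha)-1}(v).$$
The IET $(\pi,\lambda)$ translates $I_\alpha$ by $\delta_\alpha(\lambda)$.

A *suspension datum* is a vector $\tau$ with $y^t_k(\tau)>0>y^b_k(\tau)$ for $1\le k<d$. An example is $\tau=\pi_b-\pi_t$. Its heights $H=-\delta(\tau)$ are positive and satisfy
$$H_\alpha\ge y^t_{\pi_t(\alpha)-1}(\tau)\ge0,\qquad H_\alpha\ge -y^b_{\pi_b(\alpha)-1}(\tau)\ge 0.\tag{1}$$
The vector $(B_\gamma^T)^{-1}\tau$ is a suspension datum at the end of $\gamma$, with heights $B_\gamma H$.

### Dominated levels

A *system* is a pair $(f,\varphi)$ in which $f$ is a GIET with an $\infty$-complete path, $\varphi$ has bounded variation, and at least one $\varphi$-conformal measure exists. Let $x^n_\alpha$ be the left endpoint of $I^n_\alpha$, write $S_k\varphi$ for Birkhoff sums, and set
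$$\omega^n_\alpha=S_{h^n_\alpha}\varphi(x^n_\alpha),\qquad p^n_\alpha=\log\sum_{0\le k<h^n_\alpha}e^{S_k\varphi(x^n_\alpha)}.$$
Since the floors of a tower are disjoint,
$$|S_k\varphi(x)-S_k\varphi(x^n_\alpha)|\le\operatorname{Var}\varphi\qquad(x\in I^n_\alpha,\ 0\le k\le h^n_\alpha).\tag{2}$$
A conformal measure satisfies $\nu(f_nI^n)=\nu(I^n)>0$. Hence
$$\min_\alpha\omega^n_\alpha\le\operatorname{Var}\varphi,\qquad\max_\alpha\omega^n_\alpha\ge-\operatorname{Var}\varphi.\tag{3}$$

**Conventions.** The norm $\|\cdot\|$ is the sup norm. A term $O(1)$ is bounded in terms of the system and the finite paths and constants under consideration, *independently of the level*.

For a word $u$ and a vector $\xi$, define $G_u^\xi$ by $G^\xi_u(0)=0$ and $G^\xi_u(k+1)=G_u^\xi(k)+\xi_{u_k}$. This also defines $G^\xi_u(k)$ for $k<0$ when $u$ is bi-infinite. At a given level $n$ put
$$P_u(k)=G_u^{\omega^n}(k)+p^n_{u_k}.$$
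Suppose that $\gamma$ occurs from level $n$ to level $n'$, and let $u=\sigma_\gamma(\alpha)$. Then (2) gives
$$\omega^{n'}=B_\gamma\omega^n+O(1),\qquad p^{n'}_\alpha=\max_{0\le k<|u|}P_u(k)+O(1).\tag{4}$$

A *level-$n$ itinerary* is a sequence $u\in\mathcal A^{\mathbb Z}$ such that, for some $x$, we have $f_n^k(x)\in I^n_{u_k}$ for all $k$.

**Definition.** Level $n$ is *$C$-dominated* if there is a letter $\alpha_*$ such that every level-$n$ itinerary $u$ has an index $|j|\le C$ with
$$u_j=\alpha_*\qquad\text{and}\qquad P_u(j)\ge P_u(0)-C.$$

**Key Proposition.** *Every Rauzy diagram contains a finite path $\gamma_*$ with the following property. For every system there is $C$ such that every occurrence of $\gamma_*$ contains a $C$-dominated level.*

We extend $\gamma_*$ so that every letter wins along it. Good paths are then $\infty$-complete.

## 3. Consequences of the Key Proposition

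Let $f$ have an $\infty$-complete path. Let $\mathcal F_0$ be the algebra of finite unions of floors, and let $\mathcal F$ be the $\sigma$-algebra it generates.

Both $f$ and $f^{-1}$ preserve $\mathcal F_0$, and their action on it depends only on the path. To see this, fix $n$. For large $m$, each of $I^m$ and $f^{-1}I^m$ lies in a single floor of level $n$: this holds for an IET with the same path, and it is a property of the path. A floor of level $n$ therefore contains all or none of the top floors of level $m$, and all or none of the bottom floors. Finally, $f$ sends each non-top floor to the next one, and sends the union of the top floors onto $I^m$.

**Proposition 1.** *Let $(f,\varphi)$ be a system with a good path, and let $\nu$ be conformal. Every invariant set in $\mathcal F$ has $\nu$-measure $0$ or $1$.*

*Proof.* There are infinitely many $C$-dominated levels, for some fixed $C$. Let $n$ be one of them, and let $\mu$ be any conformal measure. For $X\subset I^n$, let $\widehat X$ be the part of the towers lying above $X$.

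Partition $I^n$ into at most $d^{2C+1}$ sets $X$ according to the word $(u_k)_{|k|\le C}$. For each $X$ choose $j$ as in the definition of domination. By (2),
$$\mu(\widehat X)=e^{P_u(0)+O(1)}\mu(X),\qquad \mu\big(\widehat{f_n^jX}\big)=e^{P_u(j)+O(1)}\mu(X).$$
The second set lies in tower $\alpha_*$, and $\sum_X\mu(\widehat X)=1$. So tower $\alpha_*$ has mass bounded below independently of $n$ and $\mu$.

By (2) again, there is $c_0>0$, independent of $n$ and $\mu$, such that
$$\mu(f^kI^n_{\alpha_*})\ge c_0\exp\big(S_k\varphi(x^n_{\alpha_*})-p^n_{\alpha_*}\big)\qquad(0\le k<h^n_{\alpha_*}).$$
Summing over $k$, any two conformal measures satisfy
$$\sum_{F\text{ floor of level }n}\min\big(\mu_1(F),\mu_2(F)\big)\ge c_0.\tag{5}$$

Suppose that $X\in\mathcal F$ is invariant and $0<\nu(X)<1$. The normalized restrictions $\mu_1,\mu_2$ of $\nu$ to $X$ and $X^c$ are conformal. Approximating $X$, choose $X'\in\mathcal F_0$ with $\mu_1(X'^c)+\mu_2(X')<c_0$. This contradicts (5) for large $n$. ∎

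**Proof of Theorem B.** For an IET the floors shrink, so $\mathcal F$ is the Borel $\sigma$-algebra. If $\nu_1,\nu_2$ are conformal, then so is $\nu=(\nu_1+\nu_2)/2$, and $d\nu_1/d\nu$ is invariant. By Proposition 1 it equals $1$. ∎

**Proof of the first assertion of Theorem A.** Theorem B with $\varphi=0$ shows that $T$ is uniquely ergodic. So $\mathrm{Aff}(T,\omega)\ne\emptyset$ by the result of [MMY] quoted above.

For uniqueness we pass to an invariant density, as in [MMY, §2.2]. Let $g_1,g_2\in\mathrm{Aff}(T,\omega)$. Let $f$ be the affine exchange with the same slopes and the averaged length vector. For fixed slopes, the type of a Rauzy step is decided by a linear inequality in the lengths, and the step acts linearly on them. Thus $f\in\mathrm{Aff}(T,\omega)$, and each floor of $f$ has the average length of the corresponding floors of $g_1,g_2$.

For $X\in\mathcal F_0$, let $\mu(X)$ be the length of the corresponding set for $g_1$. Then $\mu$ is additive and $\mu\le2\,\mathrm{Leb}$, so it has an $\mathcal F$-measurable density $\psi$. For $X\in\mathcal F_0$ contained in $I_\alpha$,
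$$e^{\omega_\alpha}\int_X\psi\circ f\,dx=\mu(fX)=e^{\omega_\alpha}\mu(X).$$
Hence $\psi\circ f=\psi$ a.e. Lebesgue measure is $\log Df$-conformal, so Proposition 1 gives $\psi=1$. Thus $g_1=f$, and likewise $g_2=f$. ∎

**Proof of Theorem C.** Lebesgue measure is $\varphi$-conformal. Let $Q(x)\in\mathcal F$ be the intersection of all floors containing $x$. These sets are points or intervals, and $f$ permutes them. None is periodic, because all tower heights tend to infinity.

If some $Q(x)$ has positive length, its orbit has full measure by Proposition 1. Otherwise every open interval contains a floor. Then the semi-conjugacy is injective and $\mathcal F$ is the Borel $\sigma$-algebra, so Proposition 1 gives ergodicity. ∎

Sections 4–7 prove the Key Proposition. Section 8 estimates the exceptional set.

## 4. Cylinder paths

A *cylinder vertex* $(\pi,A)$ is a vertex $\pi$ with a letter $A$ satisfying $\pi_t(A)=d$ and $\pi_b(A)=1$. At such a vertex, $d-1$ consecutive top arrows form a loop $\theta$, with
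$$\sigma_\theta(A)=A,\qquad\sigma_\theta(\beta)=\beta A\quad(\beta\ne A).$$
Let $\chi_A$ be the vector with entry $0$ at $A$ and entry $1$ at every other letter.

**Definition.** Let $\eta$ be a path ending at a cylinder vertex $(\pi',A')$. Put $W=\sigma_\eta(A')$, $w=[W]$ and $q=|W|$. For an integer $K\ge1$, we call $\eta$ a *$K$-cylinder path with core $W$* if:

- $W$ contains every letter, and $q\ge K$;
- for each $\beta\ne A'$, the bi-infinite word $u=\cdots WW\sigma_\eta(\beta)WW\cdots$ has indices $k_\pm$ with $k_+-k_->2K$ such that $(u_k)_{k<k_+}$ and $(u_k)_{k>k_-}$ are both $q$-periodic.

In particular, $\sigma_\eta(\beta)$ is a prefix of $WW\cdots$ followed by a suffix of $\cdots WW$. We write $(W_k)_{k\in\mathbb Z}$, or $W^{\mathbb Z}$, for the periodic extension of $W$.

**Lemma 2.** *Let $(\pi,\lambda)$ be uniquely ergodic and without connections, and let $K\ge1$. There is $n_0$ with the following property. If a finite path $\gamma$ begins with the first $n_0$ arrows of the path of $(\pi,\lambda)$, then every word $W=\sigma_\gamma(\alpha)$ is the core of a $K$-cylinder path starting at $\pi$. Moreover, $W^{\mathbb Z}$ is an itinerary of the IET $(\pi,[W])$.*

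*Proof.* For large $n_0$, the vector $w=[W]=B_\gamma^Te_\alpha$ is positive and projectively close to $\lambda$, and $q\ge K$. Having no connection of length less than $2K$ is an open condition. So we may assume that $T_0=(\pi,w)$, acting on $[0,q)$, has no such connection.

*Step 1: $T_0$ is a single cycle.* Consider the IET with lengths $B_\gamma^T(e_\alpha+\varepsilon(1,\dots,1))$, for small $\varepsilon>0$. The first $q$ points of the orbit of $1/2$ have itinerary $W$ and mutual distances at least $1$. The next point is within $d\varepsilon$ of $1/2$. The $T_0$-orbit of $1/2$ consists of half-integers and avoids the discontinuities, so we can let $\varepsilon\to0$. It follows that $T_0$ permutes the $q$ unit intervals cyclically, and that $[0,1)$ has itinerary $W^{\mathbb Z}$.

*Step 2: a perturbation.* Write $J_\beta=[a_\beta,a_\beta+w_\beta)$ for the intervals of $T_0$, and put $\delta=\delta(w)$. Let $\tau=\pi_b-\pi_t$, with heights $H$. Choose an irrational $\varepsilon>0$ so small that $w+\varepsilon\tau$ is positive and
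$$s:=\varepsilon\langle w,H\rangle<1/4.$$
Let $T=(\pi,w+\varepsilon\tau)$, with intervals $I_\beta$. It also acts on $[0,q)$, since the entries of $\tau$ sum to zero. For $x\in I_\beta$,
$$Tx=x+\delta_\beta-\varepsilon H_\beta,\qquad x\ge a_\beta,\qquad Tx<a_\beta+w_\beta+\delta_\beta.\tag{6}$$
The forward orbits of the interior bottom endpoints lie in $\mathbb Z+\varepsilon\mathbb Z_{<0}$, and the interior top endpoints lie in $\mathbb Z+\varepsilon\mathbb Z_{>0}$. So $T$ has no connections.

Write $\{x\}$ for the fractional part. Call the step at $x\in J_\beta$ *regular* if $\{x\}\ge\varepsilon H_\beta$. In that case $x\in I_\beta$ by (1), and
$$\lfloor Tx\rfloor=T_0\lfloor x\rfloor,\qquad\{Tx\}=\{x\}-\varepsilon H_\beta.$$

Suppose instead that the step at $x$ is not regular, and let $x\in I_{\beta'}$. Then $\{x\}<\varepsilon H_{\beta'}$, since otherwise (6) would give $\lfloor x\rfloor\in J_{\beta'}$ and the step would be regular. So (6) gives
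$$\lfloor Tx\rfloor=\lfloor x\rfloor+\delta_{\beta'}-1,\qquad\{Tx\}\ge1-s,\qquad\lfloor x\rfloor\in\overline{J_{\beta'}}.\tag{7}$$

*Step 3: the path $\eta$.* Follow the Rauzy path of $T$ until the inducing interval $[0,t)$ first has length at most $1/2$, and call this path $\eta$. A Rauzy step removes at most half of the interval, so $s<1/4<t\le1/2$.

A point $x\in[s,t)$ makes $q$ regular steps, reads $W$, and returns to $[0,t)$ at $x-s$. If $x>s$, all fractional parts along the way lie in $(0,1/2)$. By (1), the left endpoints of the intervals $TI_\beta$ have fractional part $0$ or at least $1-s$. So such an $x$ hits no endpoint of $\{I_\beta\}$ before returning.

As $s$ returns to $0$, it follows that $[s,t)$ is one interval of the induced map. Call its letter $A'$. It is last in the top row and first in the bottom row, and $\sigma_\eta(A')=W$.

A point of $[0,s)$ makes a non-regular step among its first $q$ steps. Its fractional part is then at least $1-s$. From then on it visits $[0,1)$ once every $q$ steps, moving left by $s$ each time. Since $t>s$, it returns to $[0,t)$ before any further non-regular step. So each return word $\sigma_\eta(\beta)$ with $\beta\neq A'$ is read along an orbit segment with exactly one non-regular step.

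*Step 4: the overlap.* Index $u=\cdots WW\sigma_\eta(\beta)WW\cdots$ so that this step, made at a point $x_0$, has index $0$. Define integers $i_k$, $k\in\mathbb Z$, by $i_0=\lfloor x_0\rfloor$ and $i_{k+1}=i_k+\delta_{u_k}$. By Step 3 and (7),
$$[i_k,i_k+1)\subset J_{u_k}\ \ (k<0),\qquad i_0\in\overline{J_{u_0}},\qquad[i_k-1,i_k)\subset J_{u_k}\ \ (k>0).$$

Let $k_-$ be the last index at which $i_k$ is the left endpoint of $J_{u_k}$. Let $k_+$ be the first index at which it is the right endpoint. Both exist by Step 1, and they satisfy $k_-\le0\le k_+$ and $k_-<k_+$.

The inclusion $[i_k,i_k+1)\subset J_{u_k}$ holds for all $k<k_+$, and $[i_k-1,i_k)\subset J_{u_k}$ holds for all $k>k_-$. So both half-infinite words are itineraries of $T_0$, and are $q$-periodic.

The point $i_{k_-+1}$ is the left endpoint of a bottom interval of $T_0$, and it is not $0$ by maximality of $k_-$. The point $i_{k_+}$ is the right endpoint of a top interval, and it is not $q$ by minimality of $k_+$. These two points give a connection of $T_0$ of length $k_+-k_--1$. Hence $k_+-k_->2K$. ∎

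## 5. Long twists

We first prove an inequality of Denjoy–Koksma type. Given a system, fix a suspension datum $\tau^0$ at level $0$. Let $\tau^n$ be its image at level $n$, with heights $H^n$.

**Lemma 3.** *For all $n$,*
$$|\langle\tau^n,\omega^n\rangle|\le3\,(\operatorname{Var}\varphi+\sup|\varphi|)\,\|\tau^n\|_1.$$

*Proof.* For a floor $F$ of level $n$, let $\alpha(F)$ be its tower and $x_F$ its left endpoint. Let $F$ be floor $k$ of tower $\alpha$, and let $u$ be the return word of $\alpha$ from level $0$ to level $n$.

Consider any IET following the same first $n$ arrows, with lengths $\lambda^0$ and $\lambda^n$ at levels $0$ and $n$. Computing the left endpoint of its floor $F$ in two ways gives
$$\sum_{F'\text{ left of }F}\lambda^n_{\alpha(F')}=y^t_{\pi^n_t(\alpha)-1}(\lambda^n)+\sum_{i<k}\delta_{u_i}(\lambda^0).$$
This identity is linear in $\lambda^n$ and holds on an open set. So it also holds with $\tau$ in place of $\lambda$. The last sum is then $-\sum_{i<k}H^0_{u_i}$, which lies in $[-H^n_\alpha,0]$, and $H^n_\alpha\le\|\tau^n\|_1$.

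Thus all left-to-right partial sums of the numbers $\tau^n_{\alpha(F)}$, including the total, are bounded by $3\|\tau^n\|_1$ in absolute value. Now apply summation by parts to
$$\langle\tau^n,\omega^n\rangle=\sum_F\tau^n_{\alpha(F)}\varphi(x_F).\qquad∎$$

**Definition.** Suppose that level $n$ is at a cylinder vertex $(\pi,A)$. It is *$E$-normal* if there is $z\in\mathbb R$ such that
$$p^n_\alpha\le z+\max(0,\omega^n_\alpha)+E\quad\text{for all }\alpha,\qquad p^n_\beta\ge z+\omega^n_\beta-E\quad\text{for all }\beta\ne A.$$

**Lemma 4.** *Let $\eta$ be a cylinder path with core $W$, ending at $(\pi',A')$. There is a constant $c$, depending only on $\eta$, with the following property. Suppose that $\eta\theta^N$, with $N\ge1$, occurs in a system from level $n$ to level $n'$. Put $\omega=\omega^n$, $\omega'=\omega^{n'}$ and $a=\langle w,\omega\rangle$. Then:*

1. *$\omega'=B_\eta\omega+Na\chi_{A'}+O(1)$; in particular $\omega'_{A'}=a+O(1)$.*
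2. *$N|a|\le c\|\omega\|+O(1)$.*
3. *$N|a|\le c\|\omega'\|+O(1)$ and $\|\omega\|\le c\|\omega'\|+O(1)$.*
4. *Level $n'$ is $\big(\frac cN\|\omega'\|+O(1)\big)$-normal.*

The $O(1)$ terms may depend on $N$, but $c$ does not.

*Proof.* We enlarge $c$ as needed. Part 1 is (4).

For part 2, suppose that $a\ge0$. By (3), some coordinate of $\omega'$ is at most $\operatorname{Var}\varphi$. If it is the coordinate $A'$, then $a=O(1)$. Otherwise $Na\le c\|\omega\|+O(1)$ by part 1. The case $a\le0$ is symmetric.

For part 3, let $m$ be the level at the end of $\eta$, and put
$$h=H^m_{A'}=\sum_{\beta\ne A'}\tau^m_\beta.$$
Since $h=\langle w,H^n\rangle$ and $w$ is positive, every $H^m_\alpha$ is at most $ch$. Each $\tau^m_\beta$ with $\beta\ne A'$ is a difference of two of the numbers $y^t_0(\tau^m),\dots,y^t_{d-1}(\tau^m)$. So (1) gives $|\tau^m_\beta|\le ch$. Also $\tau^m_{A'}=y^b_1(\tau^m)<0$. After $\theta^N$ we have
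$$\tau^{n'}_\beta=\tau^m_\beta\quad(\beta\neq A'),\qquad\tau^{n'}_{A'}=\tau^m_{A'}-Nh\le-Nh.$$
Apply Lemma 3 at level $n'$ and divide by $|\tau^{n'}_{A'}|$. This gives $|\omega'_{A'}|\le\frac cN\|\omega'\|+O(1)$, which is the first inequality. The second follows from the first, part 1, and the invertibility of $B_\eta$.

For part 4, let $P=P_{W^{\mathbb Z}}$ at level $n$, so that $P(k+q)=P(k)+a$. Put
$$z_0=\max_{0\le k<q}P(k),\qquad z=z_0+N\max(0,-a)\geq z_0.$$
By (4), $p^{n'}_{A'}=z_0+O(1)$.

For $\beta\ne A'$, the return word is $\sigma_\eta(\beta)W^N$. It consists of a prefix of $WW\cdots$ of length at most $c$, followed by a suffix of $\cdots WW$ of some length $L\in[Nq,Nq+c]$. In the maximum in (4), the prefix contributes at most $z_0+c|a|$. The suffix contributes
$$\omega'_\beta+\max_{-L\le k<0}P(k)+O(1),$$
and this last maximum differs from $z$ by at most $c|a|$. So level $n'$ is $(c|a|+O(1))$-normal. Now use part 3. ∎

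## 6. Ties

In this section $(\pi,A)$ is a cylinder vertex. A path $\eta$ starting at $\pi$ is *admissible* if, for some $K$, it is a $K$-cylinder path whose periodic core $W^{\mathbb Z}$ does not contain $A^K$.

Let $\xi$ satisfy $\xi_A=0$ and $\langle w,\xi\rangle=0$. Then $G^\xi:=G^\xi_{W^{\mathbb Z}}$ is $q$-periodic, and it is constant along runs of $A$. We call $\xi$ *untied* if the set of maximizers of $G^\xi$ has the form
$$M=[k_0,k_1]+q\mathbb Z,\qquad W_i=A\ \text{ for }k_0\le i<k_1,\qquad W_{k_0-1}\neq A\neq W_{k_1}.$$
Here $k_0=k_1$ is allowed. Otherwise $\xi$ is *tied*.

**Lemma 5.** *Let $\eta$ be admissible, and let $\mathcal K$ be a compact set of untied vectors. There is $\rho>0$, depending only on $\eta$ and $\mathcal K$, such that the following hold whenever $\eta\theta^N$, with $N\ge3$, occurs in a system starting at level $n$.*

1. *If $\|\omega^n\|\le R$ with $R\ge1$, then level $n$ is $qR$-dominated.*
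2. *If level $n$ is $\rho t$-normal and $\|\omega^n-t\xi\|\le\rho t$ for some $t>0$ and $\xi\in\mathcal K$, then level $n$ is $q$-dominated.*

*Proof.* A level-$n$ itinerary $u$ is a concatenation of copies of $W$ and blocks $\sigma_\eta(\beta)$, $\beta\ne A'$. Any two such blocks are separated by at least $N$ copies of $W$. So the window $[-q,q]$ meets at most one block.

By the overlap condition in the definition of a cylinder path, $u$ therefore agrees with a shift of $W^{\mathbb Z}$ on $J=[-q,K]$ or on $J=[-K,q]$. Choose $k\in[0,q)$ with $u_j=W_{k+j}$ for $j\in J$. With $P=P_{W^{\mathbb Z}}$,
$$P_u(j)-P_u(0)=P(k+j)-P(k)\qquad(j\in J).$$

For part 1, let $\alpha_*$ maximize $p^n_\alpha$. It occurs at some $j\in J$, and then $P_u(j)\ge P_u(0)-qR$.

For part 2, note that the set $M$ is locally constant on untied vectors. By compactness there is $g_0>0$ such that, for all $\xi\in\mathcal K$, we have $G^\xi\le\max G^\xi-g_0$ outside $M$. Put $\rho=g_0/(4q+2)$.

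Let $k_*$ maximize $P$ on $[k_0-1,k_1]$, and set $\alpha_*=W_{k_*}$. This letter does not depend on $u$. Translation by $q$ adds a constant to $P$. So on every translate of $[k_0-1,k_1]$ by $q\mathbb Z$, the corresponding translate of $k_*$ maximizes $P$.

*Case 1: $k$ or $k+1$ lies in $M$.* Then $k$ lies in one of these translates, whose diameter is $k_1-k_0+1\le K$. So there is $|j|\le K$ with $k+j\equiv k_*\pmod q$ and $P(k+j)\ge P(k)$.

*Case 2: neither lies in $M$.* Choose $j\in J$ with $k+j\equiv k_*\pmod q$, and let $k'=k+j-k_*+k_0\in M$. Write $G=G^{\omega^n}_{W^{\mathbb Z}}$. Since $W_{k'-1}\ne A$, normality gives
$$P(k+j)\ge P(k'-1)\ge G(k')+z-\rho t,$$
$$P(k)\le\max\big(G(k),G(k+1)\big)+z+\rho t.$$
The indices $k$, $k+1$ and $k'$ lie in $[-2q,2q]$, where $|G-tG^\xi|\le2q\rho t$. Hence
$$P(k+j)-P(k)\ge t\big(g_0-(4q+2)\rho\big)=0.\qquad∎$$

**Lemma 6.** *Let $V$ be a subspace with $\chi_A\in V\subset\{\xi_A=0\}$. There is an admissible path for which the nonzero tied vectors of $V\cap w^\perp$ lie in finitely many proper subspaces of $V\cap w^\perp$.*

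*Proof.* Fix a normalized, uniquely ergodic $(\pi,\lambda)$ without connections. Choose $K$ with $K(1-\lambda_A)>1$. A normalized IET $(\pi,\lambda')$ translates $I_A$ by $-(1-\lambda'_A)$. So its itineraries avoid $A^K$ when $\lambda'$ is close to $\lambda$.

Thus, for large $n_0$, all the paths given by Lemma 2 are admissible. If $\dim V=1$, then $V\cap w^\perp=0$ and any of them works.

Otherwise choose $\zeta\in V\setminus\mathbb R\chi_A$. Let $\sigma_n$ and $B_n$ correspond to the first $n$ arrows of the path of $\lambda$. For $n\ge n_0$ the vector $B_n\chi_A$ is positive, and we set
$$r^n_\alpha=(B_n\zeta)_\alpha/(B_n\chi_A)_\alpha.$$

Suppose that the winner and the loser have the same ratio at every step $n\ge n_0$. Then the ratios never change, and each return word from level $n_0$ involves letters of one ratio only. These words eventually contain every letter, so all ratios are equal. This contradicts $\zeta\notin\mathbb R\chi_A$.

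So at some level $n\ge n_0$, the words $U=\sigma_n(\alpha_t)$ and $U'=\sigma_n(\alpha_b)$ define linearly independent forms $[U],[U']$ on $V$. Continue from this level with top arrows only. The letter $\alpha_t$ always wins, and $\alpha_b$ loses periodically. By Lemma 2,
$$W=U'U^k,\qquad w=[U']+k[U],$$
is the core of an admissible path for every $k\geq3$.

Let $\mathcal L$ be the set of vectors $[Z]$, where $Z$ is a factor of $UU'U$ containing a letter other than $A$. This set is finite, contains $[U]$, and does not depend on $k$. Each $v\in\mathcal L$ is a nonzero form on $V$, because $\langle v,\chi_A\rangle>0$.

The forms $[U']+k[U]$ on $V$ are pairwise non-proportional. So we can fix $k\geq3$ such that $w$ is not proportional on $V$ to any $v\in\mathcal L$. Each $V\cap w^\perp\cap v^\perp$ is then a proper subspace of $V\cap w^\perp$.

Let $\xi\in V\cap w^\perp$ lie in none of these subspaces. For $|U'|+|U|\le j\le q-|U|$ we have
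$$G^\xi(j\pm|U|)=G^\xi(j)\pm\langle[U],\xi\rangle,$$
so $j$ is not a maximizer. Modulo $q$, all maximizers therefore lie in the interior of the window $[-|U|,|U'|+|U|]$, which carries the word $UU'U$. The factor between two maximizers in this window has $\xi$-sum zero, so it is a power of $A$. Thus $\xi$ is untied. ∎

## 7. Proof of the Key Proposition

Let $(\pi,A)$ be a cylinder vertex. Let $\mathcal V$ be a finite, possibly empty, family of subspaces $V$ with $\chi_A\in V\subset\{\xi_A=0\}$.

We call $\mathcal V$ a *trap* if for every $\epsilon>0$ there is a finite path $\gamma$ ending at $\pi$ with the following property. For every system there is $C$ such that each occurrence of $\gamma$, with final level $n$, satisfies one of these alternatives:

- **(D)** The occurrence contains a $C$-dominated level.
- **(T)** With $E=\epsilon\|\omega^n\|+C$, level $n$ is $E$-normal and $\omega^n$ is within distance $E$ of some $V\in\mathcal V$.

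It suffices to prove that the empty family is a trap at some cylinder vertex.

**A first trap.** Take any cylinder path $\eta$ from Lemma 2, ending at $(\pi',A')$. By Lemma 4, the paths $\eta\theta^N$ with $N$ large show that the family consisting of the single subspace $\{\xi_{A'}=0\}$ is a trap.

**Reduction.** Let $\mathcal V$ be a nonempty trap at $(\pi,A)$, and let $V_0\in\mathcal V$ have maximal dimension. Lemma 6 applied to $V_0$ gives an admissible path $\eta$, ending at some $(\pi',A')$, and proper subspaces $Y_1,\dots,Y_r$ of $V_0\cap w^\perp$.

Let $\mathcal Y$ consist of the nonzero spaces among $Y_1,\dots,Y_r$ and the spaces $V\cap w^\perp$ with $V\in\mathcal V\setminus\{V_0\}$. Put
$$\mathcal V'=\{B_\eta Y+\mathbb R\chi_{A'}:Y\in\mathcal Y\}.$$
These spaces lie in $\{\xi_{A'}=0\}$, because row $A'$ of $B_\eta$ is $w$. We claim that $\mathcal V'$ is a trap at $(\pi',A')$. Below, $c_1,c_2,c_3\geq 1$ depend only on $\eta$.

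Fix $\kappa\in(0,1/2)$. Let $\mathcal K$ be the set of unit vectors of $V_0\cap w^\perp$ at distance at least $\kappa$ from every $Y\in\mathcal Y$. It is compact and consists of untied vectors. Take $\rho\le\kappa$ as in Lemma 5.

Let $\gamma$ be a path given by the trap $\mathcal V$ for a tolerance $\epsilon$, and let $N\ge3$. Both $\epsilon$ and $N$ are fixed below. Consider an occurrence of $\gamma\eta\theta^N$ in a system, in which $\gamma$ ends at level $n$ and the whole path ends at level $n'$. If (D) holds for $\gamma$, we are done. So assume (T), and write $\omega=\omega^n$, $\omega'=\omega^{n'}$.

Choose $V\in\mathcal V$ and $v\in V$ with $\|\omega-v\|\le E$. Put
$$\zeta=v-\frac{\langle w,v\rangle}{\langle w,\chi_A\rangle}\chi_A\in V\cap w^\perp.$$
By Lemma 4(2),
$$\max\big(E,\|\omega-\zeta\|\big)\le c_1(\epsilon+1/N)\|\omega\|+O(1).$$
Now fix $\epsilon$ and $N$ so that $c_1(\epsilon+1/N)\le\rho/4$. This choice does not depend on the system.

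There is then $R\ge1$, independent of the occurrence, such that either $\|\omega\|\le R$, or $\|\omega\|>R$ and
$$\max\big(E,\|\omega-\zeta\|\big)\le\tfrac\rho2\|\omega\|\le\rho\|\zeta\|.$$
In the first case, Lemma 5(1) gives (D). In the second case $\zeta\ne0$, and if $\zeta/\|\zeta\|\in\mathcal K$, then Lemma 5(2) gives (D).

In the remaining case, $\zeta$ is within $\kappa\|\zeta\|$ of some $Y\in\mathcal Y$. (When $V\ne V_0$, take $Y=V\cap w^\perp$.) Hence $\operatorname{dist}(\omega,Y)\le4\kappa\|\omega\|$. By parts 1 and 3 of Lemma 4,
$$\operatorname{dist}\big(\omega',\,B_\eta Y+\mathbb R\chi_{A'}\big)\le c_2\kappa\|\omega\|+O(1)\le c_3\kappa\|\omega'\|+O(1).$$
Since $1/N\le\kappa$, Lemma 4(4) shows that level $n'$ is $(c_3\kappa\|\omega'\|+O(1))$-normal, after enlarging $c_3$. This is (T) for $\mathcal V'$ with tolerance $c_3\kappa$. As $\kappa$ was arbitrary, the claim follows.

**Termination.** Since $\langle w,\chi_A\rangle>0$, we have $\dim(V\cap w^\perp)=\dim V-1$ for all $V\in\mathcal V$. In passing to $\mathcal V'$, each $V\ne V_0$ is therefore replaced by at most one space, of dimension at most $\dim V$. The space $V_0$ is replaced by finitely many spaces of smaller dimension.

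So the pair (maximal dimension, number of members of that dimension) decreases lexicographically. After finitely many reductions the trap is empty. This proves the Key Proposition. ∎

## 8. The exceptional set

It remains to prove the second assertion of Theorem A. Length vectors with a connection lie in countably many hyperplanes. Let $\mathcal E$ be the set of those without connections whose path is not good.

That $\mathcal E$ is Lebesgue-null already follows from the conservativity and ergodicity of Rauzy induction (Masur and Veech; see [Y]). For its dimension we use two published results, in the form given in [AL, §§2–3].

**(a)** ([AGY], [AL]) In each Rauzy diagram there is a simplex $\Delta$ of normalized length vectors, defined by a finite initial path, with the following properties. The first return map $\mathcal R$ of normalized Rauzy induction to $\Delta$ maps each simplex $\Delta^l$ of a countable partition mod $0$ projectively onto $\Delta$. It has bounded distortion. For some $C,\varsigma>0$ and all $\epsilon\in(0,1)$,
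$$\sum_{\mathrm{Leb}(\Delta^l)\le\epsilon}\mathrm{Leb}(\Delta^l)\le C\epsilon^\varsigma.$$

**(b)** ([AD]) For such a map, if $X_n$ is a union of cylinders of depth $n$ and $\mathrm{Leb}(X_n)$ decays exponentially, then $\dim_H(\liminf X_n)<d-1$.

Rauzy diagrams are strongly connected, and adding a finite prefix to a path is an injective projective map that does not affect goodness. So it suffices to bound the dimension of $\mathcal E\cap\Delta$.

Choose a finite word $\mathbf l$ in the branches of $\mathcal R$ whose Rauzy path contains $\gamma_*$. Let $D=\Delta\setminus\bigcup_l\Delta^l$, and let $X$ be the set of points with an infinite $\mathcal R$-itinerary avoiding $\mathbf l$. Then $\mathcal E\cap\Delta$ is covered by countably many projective images of $D\cup X$.

By bounded distortion, the cylinders of depth $n$ avoiding $\mathbf l$ have exponentially small total measure. So $\dim_HX<d-1$ by (b).

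There are at most $C/\epsilon$ simplices $\Delta^l$ of measure greater than $\epsilon$. In each of them, the points within distance $r$ of $D$ are within distance $r$ of its boundary, and so have measure at most $Cr$ by convexity. By (a), the $r$-neighbourhood of $D$ in $\Delta$ has measure at most $C'(\epsilon^\varsigma+r/\epsilon)$. Taking $\epsilon=\sqrt r$ shows that $D$ has upper box dimension less than $d-1$. Hence $\dim_H\mathcal E<d-1$.

Finally, for each $n$, the condition that $\gamma_*$ occurs after level $n$ is open. It has full measure, so it is also dense. The length vectors with a good path therefore form a dense $G_\delta$. This completes the proof of Theorem A. ∎

## References

[AD] A. Avila, V. Delecroix, *Weak mixing directions in non-arithmetic Veech surfaces*, J. Amer. Math. Soc. 29 (2016).

[AGY] A. Avila, S. Gouëzel, J.-C. Yoccoz, *Exponential mixing for the Teichmüller flow*, Publ. Math. IHÉS 104 (2006).

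[AL] A. Avila, M. Leguil, *Weak mixing properties of interval exchange transformations and translation flows*, Bull. Soc. Math. France 146 (2018); arXiv:1605.03048.

[BFKT] P. Berk, K. Frączek, Ł. Kotlewski, F. Trujillo, *On measures and semiconjugacies for affine interval exchange transformations*, arXiv:2511.05069.

[BHM] X. Bressaud, P. Hubert, A. Maass, *Persistence of wandering intervals in self-similar affine interval exchange transformations*, Ergodic Theory Dynam. Systems 30 (2010).

[CG] J.-P. Conze, Y. Guivarc'h, *Marches en milieu aléatoire et mesures quasi-invariantes pour un système dynamique*, Colloq. Math. 84/85 (2000).

[CS] K. Cunha, D. Smania, *Rigidity for piecewise smooth homeomorphisms on the circle*, Adv. Math. 250 (2014).

[DY] R. Douady, J.-C. Yoccoz, *Nombre de rotation des difféomorphismes du cercle et mesures automorphes*, Regul. Chaotic Dyn. 4 (1999).

[H] M. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).

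[MMY] S. Marmi, P. Moussa, J.-C. Yoccoz, *Affine interval exchange maps with a wandering interval*, Proc. London Math. Soc. 100 (2010); arXiv:0805.4737.

[T] F. Trujillo, *On the uniqueness of affine IETs semi-conjugated to IETs*, arXiv:2411.06419.

[V] W. A. Veech, *The metric theory of interval exchange transformations I*, Amer. J. Math. 106 (1984).

[Y] J.-C. Yoccoz, *Interval exchange maps and translation surfaces*, in Homogeneous Flows, Moduli Spaces and Arithmetic, Clay Math. Proc. 10 (2010).
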